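\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\K{\mathbf K}
\def\pt{\partial}
\def\ve{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Positive Gauss-Bonnet curvature]{Positive Gauss-Bonnet curvature on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $k\geq 2$ every manifold of dimension $n\geq 2k+1$ carries a complete metric whose $k$-th Gauss-Bonnet curvature $L_k$ is positive. On a closed manifold these metrics form a $C^0$-dense, path connected set, and every Morse function is the curvature $L_k$ of some metric.
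\end{abstract}
\maketitle

\section{Introduction}

The $k$-th Gauss-Bonnet curvature of a Riemannian manifold $(M^n,g)$ is the function
\begin{equation*}
L_k=\frac1{2^k}\,\delta^{i_1\cdots i_{2k}}_{j_1\cdots j_{2k}}\,
R_{i_1i_2}{}^{j_1j_2}\cdots R_{i_{2k-1}i_{2k}}{}^{j_{2k-1}j_{2k}} .
\end{equation*}
Thus $L_1=R$ is the scalar curvature and $L_2=|Rm|^2-4|Ric|^2+R^2$. The function $L_k$ vanishes for $n<2k$, and it is the Gauss-Bonnet-Chern integrand for $n=2k$. For $n>2k$ it appears in Weyl's tube formula, in Lovelock gravity, and in the definition of the Gauss-Bonnet-Chern mass by Ge-Wang-Wu \cite{GWW}. See \cite{La2} for a survey. In this paper all manifolds are smooth and have no boundary, and all metrics are smooth.

Positivity of $L_1$ is a strong restriction. By Schoen-Yau \cite{SY} and Gromov-Lawson \cite{GL}, tori have no metric of positive scalar curvature. Hitchin \cite{Hi} showed that the space of such metrics on a closed manifold can be disconnected, and Gromov \cite{Gr2} showed that the inequality $R\geq 0$ passes to smooth $C^0$-limits of metrics. The opposite sign is unrestricted: Lohkamp \cite{Lo} proved that metrics of negative scalar curvature are $C^0$-dense when $n\geq3$. The problem of prescribing $R$ on closed manifolds was treated by Kazdan-Warner \cite{KW}.

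Labbi \cite{La1} began the corresponding study of $L_2$. He proved that positivity of $L_2$ is inherited from the fibres by the total space of a compact Riemannian submersion, after a change of metric, and that it is preserved by surgeries of codimension at least five. Botvinnik-Labbi \cite{BL} applied surgery to the stronger condition that both $R$ and the $\sigma_2$-curvature are positive. These results produce many examples, but they leave the basic problem open.

\begin{ques}
Let $k\geq2$ and $n\geq 2k+1$. Which $n$-manifolds carry a metric with $L_k>0$? Is there a topological obstruction, as there is for $k=1$?
\end{ques}

To our knowledge neither an obstruction nor a general existence theorem was known, even for $k=2$. We show that there is no obstruction.

\begin{thm}[Existence theorem]\label{thm1}
Let $k\geq2$ and $n\geq2k+1$. Every $n$-manifold $M$ carries a complete metric with $L_k>0$. If $M$ is closed, then the set of metrics with $L_k>0$ is $C^0$-dense in the space of all metrics and is path connected in the $C^\infty$ topology. The same statements hold for $L_k<0$.
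\end{thm}

In particular, in dimensions $n\geq5$ this settles the problem raised in \cite{La1} of whether a manifold with $L_2\geq0$ and $L_2\not\equiv0$ has a metric with $L_2>0$. Theorem \ref{thm1} comes from a local statement, for which we need a definition.

\begin{defn}
Let $U$ be an open subset of $(M,g)$. A function $\psi\in C_c^\infty(U)$ is \emph{attainable from $g$ in $U$} if for all $r\in\mathbb N$ and $\ve>0$ there is a metric $\tilde g$ such that $\tilde g-g$ has compact support in $U$ and
\begin{equation*}
\|\tilde g-g\|_{C^0}<\ve,\qquad \|L_k(\tilde g)-L_k(g)-\psi\|_{C^r}<\ve .
\end{equation*}
\end{defn}

\begin{thm}[Approximation theorem]\label{thm2}
Let $k\geq2$ and $n\geq2k+1$. For every Riemannian manifold $(M^n,g)$ and every open set $U\subset M$, every $\psi\in C_c^\infty(U)$ is attainable from $g$ in $U$.
\end{thm}

For an open dense set of functions the approximation can be made exact.

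\begin{thm}\label{thm3}
Let $k\geq2$, let $M$ be a closed manifold of dimension $n\geq 2k+1$, and let $f$ be a Morse function on $M$. Then the metrics with $L_k=f$ are $C^0$-dense in the space of all metrics.
\end{thm}

We do not decide whether every smooth function, for instance a constant, can be prescribed exactly.

Our proof uses the divergence structure of $L_k$, as does the work of Li-Wei-Xiong \cite{LWX}. For graphs of arbitrary codimension they wrote $L_2$ as the divergence of the mass flux plus a remainder. The remainder vanishes when the normal bundle is flat, and the flux through a level set is a multiple of its third mean curvature. This gives their positive mass theorem and Penrose inequality. We use a decomposition of the same kind in the opposite direction. We let the second fundamental form of a family of level sets oscillate rapidly, keeping the flux fixed and giving the remainder a prescribed average. This is possible when the derivative of the flux is an indefinite quadratic form, which never happens for $k=1$. The use of rapidly traversed loops with prescribed averages is Gromov's convex integration \cite{Gr1}. Moving along rank one lines inside a level set of a minor is an idea familiar from M\"uller-\v{S}ver\'ak \cite{MS}.

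The paper is arranged as follows. Section 2 contains notation and three algebraic lemmas. In section 3 we establish the divergence identity and prove Theorem \ref{thm2} under the indefiniteness assumption. A second oscillation removes that assumption in section 4. Theorems \ref{thm1} and \ref{thm3} are deduced in section 5. The last section extends all three theorems to Lovelock Lagrangians such as $R+\alpha L_2$.

\section{Preliminaries}

Throughout, $k\geq2$, $m=n-1\geq2k$ and $q=n-2k\geq1$. We use local orthonormal frames $e_A$ with dual frames $\omega^A$, and the ranges
\begin{equation*}
0\leq A,B\leq m,\qquad 1\leq a,b,c\leq m .
\end{equation*}
Vectors and covectors are identified by the metric. For a function of $\theta\in S^1=\R/\mathbb Z$, a bar denotes the mean over $S^1$.

A double form of bidegree $(p,p')$ is a section of $\Lambda^pT^*M\otimes\Lambda^{p'}TM$. All products and powers of tensors are formed by the rule
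\begin{equation*}
(\alpha\otimes u)(\alpha'\otimes u')=(\alpha\wedge\alpha')\otimes(u\wedge u').
\end{equation*}
Forms of bidegree $(p,p)$, for all $p$, commute with one another. Such a form $X$ is an endomorphism of $\Lambda^pTM$, and its trace satisfies
\begin{equation}\label{eq-trace}
\tr(gX)=(n-p)\tr X,\qquad Xg^{n-p}=(n-p)!\,(\tr X)\,dv\otimes(e_0\wedge\dots\wedge e_m).
\end{equation}
A symmetric $2$-tensor $b$ is a $(1,1)$-form. The coefficients of $b^p$ are $p!$ times its $p\times p$ minors, and $\tr b^p=p!\,\sigma_p(b)$. The curvature forms $\Omega^{AB}$ define $\Omega=\sum_{A,B}\Omega^{AB}\otimes e_A\wedge e_B$. Then $\Omega=g^2$ on the unit sphere, and
\begin{equation*}
L_k=\tr\Omega^k .
\end{equation*}

Write $[v]=v\otimes v$, and let $v\odot w$ be the symmetrized tensor product. Then
\begin{equation}\label{eq-nil}
[v]\,(v\odot w)=0,\qquad\text{and in particular}\quad [v]^2=0 .
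\end{equation}
We identify a linear functional $T$ on symmetric tensors with the quadratic form $v\mapsto T([v])$. It is \emph{indefinite} if this form takes both signs. A vector $v$ is \emph{regular null} for $T$ if $T([v])=0$ and $T(v\odot w)\neq0$ for some $w$. For a covector $\xi$ we put
\begin{equation}\label{eq-T}
T_\xi(b)=\tr\big(\Omega^{k-1}[\xi]\,b\big).
\end{equation}
If $|\xi|=1$, then $T_\xi(b)$ is the trace of the restriction of $\Omega^{k-1}b$ to $\xi^\perp$. Up to a constant, $T_\xi([v])$ equals $P(\xi,v,\xi,v)$, where $P$ is the divergence-free tensor of \cite{GWW,LWX}.

Suppose that we add to $g$ a tensor $h$ which vanishes at $x$ together with its first derivatives, and that $\pt_A\pt_Bh(x)=-\eta_A\eta_B\,b$. By the coordinate formula for the curvature and \eqref{eq-nil}, the effect at $x$ is
\begin{equation}\label{eq-change}
\Omega\longmapsto\Omega+[\eta]\,b,\qquad L_k\longmapsto L_k+k\,T_\eta(b).
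\end{equation}
Using normal coordinates and linearity, we also see that $\Omega(x)$ is a sum of products of two symmetric tensors.

Now let $(V,\gamma)$ be a Euclidean space of dimension $m$. For $K\in S^2V$ set
\begin{equation*}
\Phi(K)=(K,K^2,\dots,K^{2k}).
\end{equation*}
A polynomial on $S^2V$ is of \emph{minor type} if it is an affine function of $\Phi(K)$. By \eqref{eq-nil}, for $\varphi$ of minor type and $s\in\R$,
\begin{equation}\label{eq-line}
\begin{split}
\Phi(K+s[v])&=\Phi(K)+s\,\Phi'(K)[v],\\
\varphi'(K+s[v])(v\odot w)&=\varphi'(K)(v\odot w).
\end{split}
\end{equation}
Hence, if $v$ is regular null for $\varphi'(K)$, then $\varphi$ is constant and $\varphi'\neq0$ along the whole line $K+\R[v]$.

\begin{lem}\label{lem-null}
If $T$ is indefinite, then the tensors $[v]$ with $v$ regular null span $\ker T$.
\end{lem}
\begin{proof}
Let $T'$ be a functional vanishing on these tensors. Diagonalize $T$ and split $V=V_+\oplus V_-\oplus V_0$ according to sign. If $x\in V_+$ and $y\in V_-$ satisfy $T([x])=-T([y])=1$ and $z\in V_0$, then the vectors $\pm x\pm y+z$ are regular null. Varying the signs and scaling $z$, we find that the three summands are $T'$-orthogonal, that $T'([z])=0$, and that $T'([x])=-T'([y])$. So $T'$ is a multiple of $T$.
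\end{proof}

\begin{lem}\label{lem-irred}
Let $Q$ and $\varphi$ be of minor type, with $Q'(K_0)\neq0$. If $\varphi$ is constant on a neighbourhood of $K_0$ in $\{Q=Q(K_0)\}$, then $\varphi=c_1Q+c_2$ for some constants $c_1,c_2$.
\end{lem}
\begin{proof}
We claim that a nonconstant polynomial of minor type is irreducible. Suppose that it equals $\varphi_1\varphi_2$. It is affine on each line $K+\R[v]$, so one of the factors is constant on that line. Thus the product of $\varphi_1'(K)[v]$ and $\varphi_2'(K)[v]$ is the zero polynomial in $(K,v)$, and one of them vanishes identically. Since the $[v]$ span $S^2V$, one of the $\varphi_i$ is constant, which proves the claim.

The polynomials $Q-Q(K_0)$ and $\varphi-\varphi(K_0)$ both vanish on a piece of smooth hypersurface, so they are not coprime. The first is irreducible and the second is irreducible or zero. The lemma follows.
\end{proof}

\begin{lem}\label{lem-generic}
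Let $s$ be a function with $ds\neq0$ on an open set $U$, and let $C\subset U$ be compact. After an arbitrarily $C^\infty$-small perturbation of $g$ with compact support in $U$, we have $T_{ds}\neq0$ at every point of $C$. The same is true for one-parameter families of metrics.
\end{lem}
\begin{proof}
For $1\leq j\leq(m-2)/2$, let $\mathcal Z_j$ be the cone of complex algebraic curvature tensors $F$ on $\C^m$ such that $\tr(F^jb)=0$ for all symmetric $b$. We show that
\begin{equation}\label{eq-codim}
\operatorname{codim}\mathcal Z_j\geq m+5 .
\end{equation}
Every irreducible component of $\mathcal Z_j$ contains $0$. So it suffices to prove the same bound for the intersection of $\mathcal Z_j$ with the linear subspace of tensors $\gamma S$, where $S$ is a complex symmetric matrix.

By \eqref{eq-trace}, $\tr(\gamma^jS^jb)$ is a nonzero multiple of the derivative of $\sigma_{j+1}$ at $S$ in the direction $b$. The intersection is therefore $\{S:\mathcal N_j(S)=0\}$, where $\mathcal N_j$ is the $j$-th Newton transformation. In terms of matrix multiplication,
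\begin{equation*}
\mathcal N_0=I,\quad \mathcal N_{i+1}=\sigma_{i+1}I-S\circ\mathcal N_i,\quad
\tr\mathcal N_i=(m-i)\sigma_i,\quad \tr(S\circ\mathcal N_i)=(i+1)\sigma_{i+1}.
\end{equation*}
Let $\mathcal N_j(S)=0$. These identities give $\sigma_i(S)=0$ for all $i\geq j$, so the characteristic polynomial of $S$ depends on at most $j-1$ parameters. Similar complex symmetric matrices are orthogonally similar \cite[Chapter XI]{Ga}. Hence each characteristic polynomial accounts for finitely many $O(m,\C)$-orbits.

The minimal polynomial of $S$ has degree at most $j$. If $d_1,d_2,\dots$ are the degrees of the invariant factors of $S$, its centralizer has dimension
\begin{equation*}
\sum_{i,i'}\min(d_i,d_{i'})\geq\frac1j\sum_{i,i'}d_id_{i'}=\frac{m^2}j
\end{equation*}
by the formula of Frobenius \cite[Chapter VIII]{Ga}. The commutator with $S$ maps skew matrices to symmetric ones and symmetric matrices to skew ones. These two maps are adjoint up to sign, so they have equal rank. Thus the orbit of $S$ has dimension at most $\frac12(m^2-m^2/j)$, and the codimension in question is at least
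\begin{equation*}
\frac m2-j+1+\frac{m^2}{2j}\geq2+\frac{m^2}{m-2}>m+4 .
\end{equation*}
This proves \eqref{eq-codim}.

The equation $T_{ds}=0$ says that the restriction of $\Omega$ to $\ker ds$ lies in $\mathcal Z_{k-1}$. For a fixed $1$-jet of the metric, this restriction is an affine surjective function of the second derivatives. So the $2$-jets with $T_{ds}=0$ form, locally, a finite union of submanifolds of codimension at least $n+4$. By Thom's transversality theorem, generic metrics and generic one-parameter families avoid them. Finally we multiply the perturbation by a cutoff function equal to $1$ near $C$.
\end{proof}

\section{Deformations with constant flux}

Let $t$ be a function with $dt\neq0$ on an open set $U$. Put $N=|dt|^{-1}$, $\nu=N\nabla t$ and $V=\nu^\perp$. Denote by $\gamma$, $K$ and $\Omega^\gamma$ the metric, the second fundamental form and the curvature of the level sets. In this section $\nabla$ applied to tensors on the level sets is their intrinsic covariant derivative. In local coordinates $(t,y)$ with $y$ constant along the gradient lines,
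\begin{equation*}
g=N^2dt^2+\gamma,\qquad K=\frac1{2N}\pt_t\gamma .
\end{equation*}
The following identity is the basis of the construction.

\begin{prop}\label{prop-div}
We have
\begin{equation}\label{eq-div}
L_k=B-2k\dv(Q\nu+Y),
\end{equation}
where $Y$ is tangent to the level sets and the following hold.
\begin{enumerate}
\item $B$ and $Q$ are polynomials of minor type in $K$, with coefficients determined by $\gamma$ and $\Omega^\gamma$. The degree of $Q$ is $2k-1$, and $Q'(K)=T_\nu$.
\item $B=\frac{(-1)^{k-1}}{2k-1}\tr K^{2k}$ plus terms of lower degree in $K$.
\item $Y$ is an affine function of $K^p$ and $\nabla(K^p)$, $1\leq p\leq2k-2$, with coefficients determined by $\gamma$, $\Omega^\gamma$ and $\nabla\log N$.
\end{enumerate}
\end{prop}

\begin{rem}
This is Chern's transgression \cite{Ch}, and $Q$ is the boundary term of Lovelock gravity \cite{My}. For $k=2$ and a hypersurface of $\R^n$ we have $Q=4\sigma_3(K)$, which is the boundary integrand of \cite{LWX} up to a constant. We give the proof because we need the exact dependence on $K$.
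\end{rem}

\begin{proof}
Take $e_0=\nu$. Let $D$ be the exterior covariant derivative of the connection induced on $V$, and let $\Theta$ be its curvature. Regard $\gamma=\sum\omega^a\otimes e_a$ and the covariant derivative $\beta$ of $\nu$ as $V$-valued $1$-forms on $U$. On $V$ we have $\beta=K$ and $\Theta=\Omega^\gamma$, while $\beta(\nu)$ is the tangential gradient of $-\log N$. The structure equations give
\begin{equation*}
D\gamma=\omega^0\wedge\beta,\qquad D\Theta=0,\qquad \Omega=F-2(1\otimes\nu)D\beta,\qquad F:=\Theta-\beta^2 .
\end{equation*}
Expand $\Omega^kg^q$ with $g=\gamma+\omega^0\otimes\nu$, and identify $\Lambda^mV$ with $\R$ locally. By \eqref{eq-trace},
\begin{equation*}
q!\,L_k\,dv=q\,\omega^0\wedge F^k\gamma^{q-1}-2k\,D\beta\,F^{k-1}\gamma^q .
\end{equation*}
Set
\begin{equation*}
\Psi=\sum_{i=0}^{k-1}\frac{(-1)^i}{2i+1}\binom{k-1}{i}\beta^{2i+1}\Theta^{k-1-i}.
\end{equation*}
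Then $D\Psi=D\beta\,F^{k-1}$, and hence
\begin{equation*}
d(\Psi\gamma^q)=D\beta\,F^{k-1}\gamma^q+q\,\omega^0\wedge\Psi\beta\gamma^{q-1}.
\end{equation*}
Combining the last identities, we obtain
\begin{equation*}
q!\,L_k\,dv=q\,\omega^0\wedge(F^k+2k\Psi\beta)\gamma^{q-1}-2k\,d(\Psi\gamma^q).
\end{equation*}
Write $\Psi\gamma^q=q!\,\iota_{Q\nu+Y}dv$. This gives \eqref{eq-div} with
\begin{equation*}
Q=\tr\big(\Psi|_V\big),\qquad B=\tr\big((F^k+2k\Psi\beta)|_V\big).
\end{equation*}
Differentiating in $K$ gives $Q'(K)b=\tr((\Omega^\gamma-K^2)^{k-1}b)$, which is $T_\nu(b)$ by the Gauss equation. The coefficient of $\tr K^{2k}$ in $B$ is $(-1)^k+(-1)^{k-1}\frac{2k}{2k-1}$. This proves (1) and (2).

The field $Y$ is determined by the restriction of $(\iota_\nu\Psi)\gamma^q$ to $V$. The Codazzi equation gives
\begin{equation*}
\iota_\nu\Theta=2\beta(\nu)K-2\sum_a(1\otimes e_a)\nabla_aK\qquad\text{on }V .
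\end{equation*}
So $\iota_\nu\Psi|_V$ is a combination of the terms
\begin{align*}
&\beta(\nu)K^{2i}(\Omega^\gamma)^{k-1-i},&&0\leq i\leq k-1,\\
&\sum_a(1\otimes e_a)(\nabla_aK)K^{2i+1}(\Omega^\gamma)^{k-2-i},&&0\leq i\leq k-2 .
\end{align*}
Since $(2i+2)(\nabla_aK)K^{2i+1}=\nabla_a(K^{2i+2})$, we get (3).
\end{proof}

\begin{rem}
A simple example shows the mechanism. On the torus $T^5$ take
\begin{equation*}
g=dt^2+e^{6u(t)}(dy_1^2+dy_2^2+dy_3^2)+e^{-2u(t)}dy_4^2
\end{equation*}
with $u$ periodic. Then $K=u'\operatorname{diag}(3,3,3,-1)$, $Q=-2\sigma_3(K)=0$ and $Y=0$. Thus $L_2=B=-8\sigma_4(K)=216(u')^4\geq0$.
\end{rem}

The next lemma provides loops along which $Q$ is constant and which change the average of the top minors only.

\begin{lem}\label{lem-loop}
Suppose that $T_{dt}$ is indefinite on $U$, and let $w\in C_c^\infty(U)$. There is a smooth family $\K(x,\theta)\in S^2V_x$, $\theta\in S^1$, equal to $K(x)$ for $x$ outside a compact subset of $U$, such that
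\begin{equation}\label{eq-loop}
Q(\K)=Q(K),\qquad Q'(\K)\neq0,\qquad \overline{\Phi(\K)}=\Phi(K)+(0,\dots,0,w\gamma^{2k}).
\end{equation}
\end{lem}
\begin{proof}
Let $E_x$ be the linear span of $\Phi(S^2V_x)$. Linear functionals on $E_x$ correspond to polynomials of minor type which vanish at $0$. The kernels $E_x^0$ of the functionals corresponding to $Q-Q(0)$ form a smooth vector bundle $E^0$ over $U$. The element $\Delta=(0,\dots,0,\gamma^{2k})$ is the leading coefficient of the polynomial $s\mapsto\Phi(s\gamma)$, so it lies in $E_x$. It lies in $E^0_x$ because $Q$ has degree $2k-1$.

\emph{Step 1: a local frame of $E^0$.} Fix $x_0\in U$. By Lemma \ref{lem-null} there are regular null vectors $v_1,\dots,v_l$ of $Q'(K(x_0))$ such that the $[v_i]$ form a basis of its kernel. By the implicit function theorem they extend to smooth functions $v_i(x,K')$, defined for $(x,K')$ near $(x_0,K(x_0))$, which have the same properties with respect to $Q'(K')$. For $x$ near $x_0$ and $z$ in a small ball about $0$ in $\R^l$, define the chain
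\begin{equation}\label{eq-chain}
K_0=K(x),\qquad K_i=K_{i-1}+z_i[v_i(x,K_{i-1})]\quad(1\leq i\leq l).
\end{equation}
By \eqref{eq-line} it stays in the level set of $Q$. At $x=x_0$, the map $z\mapsto K_l$ parametrizes a neighbourhood of $K(x_0)$ in this level set, since its differential at $0$ has the columns $[v_i]$. Put
\begin{equation*}
X_{z,i}(x)=\Phi'(K_l)[v_i(x,K_l)]\in E_x^0 .
\end{equation*}
Suppose that a functional on $E_{x_0}$ annihilates all the $X_{z,i}(x_0)$. The derivative of the corresponding polynomial then vanishes on the tangent spaces of the level set near $K(x_0)$. By Lemma \ref{lem-irred} the polynomial is a multiple of $Q-Q(0)$. Hence the $X_{z,i}(x_0)$ span $E_{x_0}^0$, and finitely many of the $X_{z,i}$ form a frame of $E^0$ near $x_0$.

By a partition of unity, $w\Delta$ is therefore a finite sum of terms $\mu X_{z,i}$. In each term, $\mu$ is a smooth function with compact support in an open set $U'\subset U$ on which the corresponding chains are defined.

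\emph{Step 2: the loops.} Assign disjoint open intervals of $S^1$ to these terms, and put $\K=K$ outside the intervals. Consider one term $\mu X_{z,i}$ and its interval $J$. Choose $\chi\in C_c^\infty(U')$ with $0\leq\chi\leq1$ and $\chi=1$ on $\supp\mu$. Let $K_0,\dots,K_l$ be the chain \eqref{eq-chain} with parameter $\chi(x)z$. Choose $\alpha_1,\dots,\alpha_l,\zeta\in C_c^\infty(J)$ such that each $\alpha_j$ equals $1$ on the supports of all later functions in this list, and
\begin{equation*}
\int_J\alpha_j\,d\theta=0,\qquad\int_J\zeta\,d\theta=1 .
\end{equation*}
For $\theta\in J$ define
\begin{equation*}
\K=K+\sum_{j=1}^l\alpha_j(\theta)(K_j-K_{j-1})+\mu\,\zeta(\theta)[v_i(x,K_l)],
\end{equation*}
and extend it by $K$ for $x\notin U'$. Each value of $\K$ lies on one of the lines $K_{j-1}+\R[v_j(x,K_{j-1})]$ or $K_l+\R[v_i(x,K_l)]$. By \eqref{eq-line} we have $Q(\K)=Q(K)$, $Q'(\K)\neq0$ and
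\begin{equation*}
\Phi(\K)=\Phi(K)+\sum_{j=1}^l\alpha_j(\theta)\big(\Phi(K_j)-\Phi(K_{j-1})\big)+\zeta(\theta)\,\mu X_{z,i}.
\end{equation*}
So the integral of $\Phi(\K)-\Phi(K)$ over $J$ is $\mu X_{z,i}$. Summing over the intervals gives \eqref{eq-loop}.
\end{proof}

\begin{lem}\label{lem-corr}
Let $T(x,\theta)$ be a smooth family of nonzero functionals on $S^2V_x$, and let $e(x,\theta)$ be a smooth function with $\bar e=0$. There is a smooth family $h(x,\theta)\in S^2V_x$ such that $\pt_\theta\big(T(\pt_\theta h)\big)=e$, and $h(x,\cdot)=0$ whenever $e(x,\cdot)=0$.
\end{lem}
\begin{proof}
View $T$ as a tensor. Let $Z=T/|T|^2$, let $\Pi$ be the orthogonal projection onto $\ker T$, and let $e_1$ be the primitive of $e$ in $\theta$ with mean zero. For $c\in\R$ and $X\in S^2V_x$, the family
\begin{equation*}
y=(e_1+c)Z+\Pi X
\end{equation*}
satisfies $\pt_\theta(T(y))=e$. We need to arrange that $\bar y=0$.

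The linear map $(c,X)\mapsto c\bar Z+\bar\Pi X$ is onto $S^2V_x$. Indeed, let $S$ be orthogonal to its image. Then $\overline{|\Pi S|^2}=0$, so $S=\langle S,Z\rangle T$ for all $\theta$. The function $\langle S,Z\rangle$ has mean zero, so it vanishes for some $\theta$, and $S=0$.

Now take $(c,X)$ to be the solution of least norm of $c\bar Z+\bar\Pi X=-\overline{e_1Z}$. It depends smoothly on $x$ and linearly on $e$. Let $h$ be the primitive of $y$ with mean zero.
\end{proof}

\begin{prop}\label{prop-indef}
If $T_{dt}$ is indefinite on $U$, then every $\psi\in C_c^\infty(U)$ is attainable from $g$ in $U$.
\end{prop}
\begin{proof}
Since $m\geq2k$, the constant $\tr\gamma^{2k}=m!/(m-2k)!$ is nonzero. Define $w$ by
\begin{equation*}
\frac{(-1)^{k-1}}{2k-1}\,w\tr\gamma^{2k}=\psi ,
\end{equation*}
and let $\K$ be given by Lemma \ref{lem-loop}. The first component of the last identity in \eqref{eq-loop} says that $\overline\K=K$. So there is a unique $h_1(x,\theta)$ with mean zero and $\pt_\theta h_1=2N(\K-K)$. Fix $r$. For large $\lambda$ consider
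\begin{equation*}
g_\lambda(x)=g(x)+\sum_{i=1}^{r+2}\lambda^{-i}h_i(x,\lambda t(x)),
\end{equation*}
where $h_2,\dots,h_{r+2}$ are to be chosen. All the $h_i$ take values in $S^2V$ and are extended by $h_i(\nu,\cdot)=0$. Thus $g_\lambda=N^2dt^2+\gamma_\lambda$, with the same $N$ and $\nu$.

Let $K_\lambda$ be the new second fundamental form. The tensors $\gamma_\lambda$, $K_\lambda$ and all their derivatives in $y$ are smooth functions of $(x,\theta,\lambda^{-1})$, evaluated at $\theta=\lambda t$. At $\lambda^{-1}=0$ they reduce to $\gamma$, $\K$ and their derivatives. Hence the same smoothness holds for the quantities
\begin{equation*}
\mathcal B=N\sqrt{\det\gamma}\,B,\qquad \mathcal Y=2kN\sqrt{\det\gamma}\,Y,\qquad \mathcal Q=2k\sqrt{\det\gamma}\,Q
\end{equation*}
computed for $g_\lambda$. Identity \eqref{eq-div} becomes
\begin{equation}\label{eq-twoscale}
N\sqrt{\det\gamma_\lambda}\;L_k(g_\lambda)=\mathcal B-\pt_{y^a}\mathcal Y^a-\pt_t\mathcal Q-\lambda\,\pt_\theta\mathcal Q .
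\end{equation}
Since $Q(\K)=Q(K)$, the function $\pt_\theta\mathcal Q$ vanishes at $\lambda^{-1}=0$. So the last term is smooth in $\lambda^{-1}$ as well, and it has mean zero in $\theta$. Taylor's formula gives
\begin{equation}\label{eq-exp}
L_k(g_\lambda)=\sum_{i=0}^r\lambda^{-i}\ell_i(x,\lambda t)+\lambda^{-r-1}\mathcal R(x,\lambda t,\lambda^{-1}),
\end{equation}
with smooth functions $\ell_i$ and $\mathcal R$ which do not depend on the coordinates $y$.

At $\lambda^{-1}=0$, the first three terms on the right of \eqref{eq-twoscale} are affine in $\Phi(\K)$ and its derivatives in $x$, with coefficients independent of $\theta$. Their mean is therefore obtained by substituting $\Phi(K)+w\Delta$ for $\Phi(\K)$. By Proposition \ref{prop-div}, only the leading term of $B$ involves the last component of $\Phi$. Hence, for any choice of $h_2,\dots,h_{r+2}$,
\begin{equation}\label{eq-mean}
\overline{\ell_0}=L_k(g)+\psi .
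\end{equation}

For $0\leq i\leq r$, the term containing $h_{i+2}$ changes $\gamma_\lambda$ by $O(\lambda^{-i-2})$. It changes $K_\lambda$ by $\lambda^{-i-1}\pt_\theta h_{i+2}/2N+O(\lambda^{-i-2})$. By \eqref{eq-twoscale} it leaves $\ell_0,\dots,\ell_{i-1}$ unchanged and adds
\begin{equation*}
-\frac k{N^2}\,\pt_\theta\big(Q'(\K)\pt_\theta h_{i+2}\big)
\end{equation*}
to $\ell_i$. By Lemma \ref{lem-corr} we can choose $h_2,\dots,h_{r+2}$ one after another so that $\ell_0,\dots,\ell_r$ are independent of $\theta$. They vanish for $x$ outside a compact set containing the supports of $\psi$ and $h_1$.

Now \eqref{eq-exp} and \eqref{eq-mean} give $\|L_k(g_\lambda)-L_k(g)-\psi\|_{C^r}=O(\lambda^{-1})$. Also $\|g_\lambda-g\|_{C^0}=O(\lambda^{-1})$, so $\tilde g=g_\lambda$ works for large $\lambda$.
\end{proof}

\section{The proof of Theorem \ref{thm2}}

In general $T_{dt}$ is not indefinite; on the round sphere it is positive on $\ker dt$. We therefore begin with an oscillation of bounded curvature. It cannot change the local average of $L_k$. However, it moves the required change into thin layers, and in those layers it creates an indefinite direction.

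\begin{lem}\label{lem-G}
Suppose that $T_\eta\neq0$ at a point. Then there are a covector $\xi$ and a symmetric tensor $c$ at this point such that $T_\eta(c)=0$ and $G(c,\cdot)$ is indefinite, where
\begin{equation*}
G(b,b')=\tr\big(\Omega^{k-2}[\eta][\xi]\,b\,b'\big).
\end{equation*}
\end{lem}
\begin{proof}
Choose $\xi$ with $T_\eta([\xi])=\tr(\Omega^{k-2}[\eta][\xi]\Omega)\neq0$. Since $\Omega$ is a sum of products $bb'$, the symmetric bilinear form $G$ is nonzero. By \eqref{eq-nil}, $G([v],[v])=0$ for all $v$.

We claim that $G$ has rank at least three. Otherwise its quadratic form is semidefinite or is a product of two nonzero linear functionals. In the first case its zero set is a proper subspace containing every $[v]$, which is impossible. In the second case the product of two nonzero polynomials in $v$ vanishes identically, which is also impossible.

Consequently there is $c$ with $T_\eta(c)=0$, $G(c,g)=0$ and $G(c,\cdot)\neq0$. The quadratic form $v\mapsto G(c,[v])$ is nonzero and has trace $G(c,g)=0$. So it is indefinite.
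\end{proof}

\begin{prop}\label{prop-nonzero}
Let $s$ be a function on $U$ with $T_{ds}\neq0$ everywhere. Then every $\psi\in C_c^\infty(U)$ is attainable from $g$ in $U$.
\end{prop}
\begin{proof}
Put $\eta=ds$ and $Z=T_\eta/(k|T_\eta|^2)$, so that $kT_\eta(Z)=1$. By Lemma \ref{lem-G} and continuity, we can cover $\supp\psi$ by finitely many open sets $U_j\subset U$ with the following property. On $U_j$ there are a function $t_j$ and a smooth section $c_j$ of $\ker T_\eta$ such that $G_j(c_j,\cdot)$ is indefinite, where $G_j$ is the form $G$ for $\xi=dt_j$.

Choose $\rho_j,\chi_j\in C_c^\infty(U_j)$ with $\sum\rho_j=1$ on $\supp\psi$ and $\chi_j=1$ on $\supp\rho_j$. Choose $\alpha_j,\zeta_j\in C^\infty(S^1)$ such that the $\alpha_j$ have disjoint supports, $\alpha_j=1$ on $\supp\zeta_j$, $\overline{\alpha_j}=0$ and $\overline{\zeta_j}=1$. For a constant $\Lambda$ define
\begin{equation*}
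b(x,\theta)=\Big(1-\sum_j\rho_j\zeta_j(\theta)\Big)\psi Z+\Lambda\sum_j\chi_j\alpha_j(\theta)c_j .
\end{equation*}
Then
\begin{equation}\label{eq-b}
\bar b=0,\qquad kT_\eta(b)=\psi-\sum_j\psi\rho_j\zeta_j(\theta).
\end{equation}
On the compact set $\supp\rho_j\times\supp\zeta_j$ we have $b=\Lambda c_j+(1-\rho_j\zeta_j)\psi Z$, and the second summand does not depend on $\Lambda$. So we can fix $\Lambda$ so large that, for all $j$,
\begin{equation}\label{eq-ind}
T_{dt_j}+(k-1)G_j(b,\cdot)\quad\text{is indefinite on }\supp\rho_j\times\supp\zeta_j .
\end{equation}

Let $h_0(x,\theta)$ be the solution of $\pt_\theta^2h_0=-b$ with mean zero. Fix $r$ and $\ve$, and consider
\begin{equation*}
g_\mu(x)=g(x)+\sum_{i=0}^r\mu^{-i-2}h_i(x,\mu s(x)).
\end{equation*}
The $2$-jet of $g_\mu$ is a smooth function of $(x,\theta,\mu^{-1})$, evaluated at $\theta=\mu s$. By \eqref{eq-change}, its curvature at $\mu^{-1}=0$ is $\Omega+[\eta]b$. Thus $L_k(g_\mu)$ has an expansion of the form \eqref{eq-exp} with $\ell_0=L_k(g)+kT_\eta(b)$. For $i\geq1$, the term containing $h_i$ leaves $\ell_0,\dots,\ell_{i-1}$ unchanged and adds $-kT_\eta(\pt_\theta^2h_i)$ to $\ell_i$. Taking the $h_i$ to be suitable multiples of $Z$, with compact support in $x$, we make $\ell_1,\dots,\ell_r$ independent of $\theta$. By \eqref{eq-b},
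\begin{equation}\label{eq-first}
\|g_\mu-g\|_{C^0}+\Big\|L_k(g_\mu)-L_k(g)-\psi+\sum_j\psi_j\Big\|_{C^r}=O(\mu^{-1}),
\end{equation}
where $\psi_j=\psi\rho_j\,\zeta_j(\mu s)$.

The functions $\psi_j$ are supported in the pairwise disjoint compact sets
\begin{equation*}
C_j=\{x\in\supp\rho_j:\ \mu s(x)\in\supp\zeta_j\}.
\end{equation*}
Since $[\eta]^2=0$, the functional $T_{dt_j}$ of the metric $g_\mu$ equals $T_{dt_j}+(k-1)G_j(b,\cdot)+O(\mu^{-1})$ on $C_j$. By \eqref{eq-ind} we can fix $\mu$ so large that it is indefinite on $C_j$ for all $j$, and that the left side of \eqref{eq-first} is less than $\ve/2$.

Choose disjoint open neighbourhoods $W_j\subset U_j$ of the $C_j$ on which indefiniteness persists. By Proposition \ref{prop-indef}, $\psi_j$ is attainable from $g_\mu$ in $W_j$. We make these modifications simultaneously, with total error less than $\ve/2$. Together with \eqref{eq-first}, this proves the proposition.
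\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $\psi$ as a finite sum of functions $\psi_i$ with compact support in coordinate domains $U_i\subset U$, and let $s_i$ be a coordinate on $U_i$. We treat the $\psi_i$ one at a time. By Lemma \ref{lem-generic}, a $C^\infty$-small perturbation of the current metric, supported in $U_i$, gives $T_{ds_i}\neq0$ on a neighbourhood of $\supp\psi_i$. Proposition \ref{prop-nonzero} then adds $\psi_i$ to $L_k$. We measure all errors with the initial metric $g$. Each can be made arbitrarily small, and there are finitely many.
\end{proof}

\begin{rem}\label{rem-param}
Theorem \ref{thm2} also holds for a smooth family $g_\tau$, $\tau\in(0,1)$, and a function $\psi\in C_c^\infty(M\times(0,1))$. The resulting family is smooth and agrees with $g_\tau$ outside a compact subset of $M\times(0,1)$. To see this, let $x$ range over $M\times(0,1)$ in sections 3 and 4, and take all open sets and cutoff functions there. Every choice was made by a local smooth construction and a partition of unity, and $L_k$ contains no derivative in $\tau$. The dimension of the base enters only in Lemma \ref{lem-generic}, which covers this case.
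\end{rem}

\section{The proofs of Theorem \ref{thm1} and Theorem \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $g$ be any complete metric on $M$, and let $0<\ve<1$. Write $1-L_k(g)=\sum_{i\geq1}\psi_i$, where $\psi_i\in C_c^\infty(U_i)$ and the $U_i$ form a locally finite cover. Apply Theorem \ref{thm2} to $\psi_1,\psi_2,\dots$ in turn, with $r=0$ and errors less than $2^{-i-1}\ve$, measured with $g$. Near each point the metric changes only finitely often. So we obtain a smooth metric $\tilde g$ with
\begin{equation*}
|\tilde g-g|_g\leq\ve/2,\qquad|L_k(\tilde g)-1|\leq\ve/2 .
\end{equation*}
It is complete and has $L_k>0$. This proves existence and density.

Now let $M$ be closed, and let $g_0$ and $g_1$ have $L_k>0$. The metrics $g_\tau=(1-\tau)g_0+\tau g_1$ have $L_k>0$ for $\tau$ near $0$ and $1$. Hence there is $\psi\in C_c^\infty(M\times(0,1))$ with $L_k(g_\tau)+\psi>0$ on $M\times[0,1]$. Remark \ref{rem-param} gives a smooth path from $g_0$ to $g_1$ along which $L_k>0$. Reversing the signs gives the statements for $L_k<0$.
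\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $g$ be any metric. We first make a $C^0$-small change of $g$ so that $L_k=f$ near the critical points of $f$.

Let $p$ be a critical point, and take coordinates $x$ centred at $p$ with first coordinate $s$. By Lemma \ref{lem-generic} we may assume that $T_{ds}\neq0$ at $p$. Fix a symmetric tensor $Z$ with constant coefficients such that $kT_{ds}(Z)=1$ at $p$. By \eqref{eq-change}, adding $-\frac c2s^2Z$ to the metric changes $L_k(p)$ by $c$ and does not change $T_{ds}$ at $p$. So we can arrange that $L_k(p)=f(p)$.

Next let $u$ be a homogeneous polynomial of degree $i+2$, where $i\geq1$. Adding $uZ$ changes $L_k$ by $-\mathcal Pu+O(|x|^{i+1})$. Here $\mathcal P$ is the second order operator with constant coefficients and symbol $\xi\mapsto kT_\xi(Z)$, evaluated at $p$. Since $\mathcal P\neq0$, it maps the homogeneous polynomials of degree $i+2$ onto those of degree $i$; its adjoint is multiplication by a nonzero polynomial. Taking $i=1$ and then $i=2$, we make the $2$-jets of $L_k$ and $f$ agree at $p$. All these additions become $C^0$-small when they are cut off in a small ball.

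By the Morse lemma there is a local diffeomorphism $\phi$ with $\phi(p)=p$, $d\phi_p=\mathrm{id}$ and $L_k\circ\phi=f$ near $p$. Cutting off $\phi-\mathrm{id}$ in a small ball gives a diffeomorphism of $M$ which is $C^1$-close to the identity. We pull back the metric by it and repeat the procedure at each critical point. The result is a metric $g_1$, arbitrarily $C^0$-close to $g$, with $L_k(g_1)=f$ near all critical points.

Choose an open set $U\supset\supp(f-L_k(g_1))$ whose closure contains no critical point of $f$. By Theorem \ref{thm2} there is a metric $g_2$, arbitrarily $C^0$-close to $g_1$, such that $L_k(g_2)=f+e$, where $e\in C_c^\infty(U)$ is arbitrarily $C^2$-small. Put $f_\tau=f+\tau e$ for $\tau\in[0,1]$, and define
\begin{equation*}
X_\tau=-\frac{e\,\nabla f}{\langle\nabla f,\nabla f_\tau\rangle}\quad\text{on }U,\qquad X_\tau=0\quad\text{elsewhere},
\end{equation*}
using the metric $g_1$. This vector field is smooth and $C^1$-small, and $X_\tau f_\tau=-e$. Its flow $\phi_\tau$ therefore satisfies $f_\tau\circ\phi_\tau=f$. Hence $L_k(\phi_1^*g_2)=f$. Since $\phi_1$ is $C^1$-close to the identity, $\phi_1^*g_2$ is $C^0$-close to $g_1$.
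\end{proof}

\section{Positive curvature in Lovelock gravity}

The Lagrangians of Lovelock gravity are linear combinations of the $L_j$. The simplest one beyond the scalar curvature is the Einstein-Gauss-Bonnet Lagrangian $R+\alpha L_2$.

\begin{thm}\label{thm-lovelock}
Let $k\geq2$, $n\geq2k+1$ and $\mathcal L=a_1L_1+\dots+a_kL_k$, where the $a_j$ are constants and $a_k\neq0$. Then Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} hold with $\mathcal L$ in place of $L_k$. In particular, for every $\alpha\neq0$, every closed manifold of dimension at least five has a metric with $R+\alpha L_2>0$.
\end{thm}
\begin{proof}
Write $\mathcal L=\tr p(\Omega)$ with $p(z)=\sum a_jz^j$. Replace $kT_\xi(b)$ by $\tr(p'(\Omega)[\xi]b)$, and replace $k(k-1)G(b,b')$ by $\tr(p''(\Omega)[\eta][\xi]bb')$. Then \eqref{eq-change} remains true. The proof of Proposition \ref{prop-div} applies to each $L_j$, $1\leq j\leq k$. Summing the identities gives \eqref{eq-div} for $\mathcal L$, with the leading term of $B$ multiplied by $a_k$. So section 3 carries over.

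The homogeneity of $L_k$ was used in only two places: in Lemma \ref{lem-generic}, and in Lemma \ref{lem-G} to find $\xi$ with $G\neq0$. Let $P$ be a polynomial of degree $j$ with $1\leq j\leq k-1$, and consider the variety
\begin{equation*}
\{F:\ \tr(P(F)b)=0\text{ for all symmetric }b\}
\end{equation*}
of complex algebraic curvature tensors on $\C^m$. Its cone at infinity is contained in $\mathcal Z_j$, so its codimension is at least $m+5$ by \eqref{eq-codim}. If $P$ is a nonzero constant, the variety is empty. Taking $P=p'$ proves Lemma \ref{lem-generic} for $\mathcal L$.

Next let $|\eta|=1$ and $\xi\perp\eta$, and let $F$ be the restriction of $\Omega$ to $\eta^\perp$. By \eqref{eq-trace}, $k(k-1)G(g,g)=\tr(P(F)[\xi])$. Here $P$ is obtained from $p''$ by multiplying the coefficient of $z^i$ by $(m-2i-1)(m-2i-2)>0$, so $P$ has degree $k-2$. Thus the perturbation in Lemma \ref{lem-generic} can also be chosen so that at each point of $C$ some $\xi$ has $G\neq0$, with $\eta=ds$. We add this open condition to the hypotheses of Lemma \ref{lem-G} and Proposition \ref{prop-nonzero}. The rest of sections 4 and 5 is unchanged.
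\end{proof}

\end{document}
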